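\documentclass[reqno,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumitem,a4wide,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{cit}[theorem]{Citation}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{main:main}{Theorem~\ref{thrm:main}}
\newtheorem*{main:linear}{Corollary~\ref{cor:linear}}
\newtheorem*{main:geometric}{Corollary~\ref{cor:geometric}}
\newtheorem*{main:inherit}{Theorem~\ref{thrm:inherit}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
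\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\F}{\mathrm{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\core}{core}

\begin{document}

\title[Simple groups, quasi-retracts and finiteness properties]{Trees of infinite degree, quasi-retracts of simple groups and finiteness properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely generated group is a subgroup and a quasi-retract of a simple group with the same finiteness properties $\F_n$ and $\FP_n(R)$. The only exceptions are the finitely presented groups with unsolvable word problem, for which the properties $\F_n$ cannot be matched, although the properties $\FP_n(R)$ still can. This was known for linear groups over $\Q$, and it answers a question of Llosa Isenrich, Schesler and Wu about linear groups over $\C$. It also shows that the groups arising as quasi-retracts of finitely presented simple groups are exactly the finitely presented groups with solvable word problem. Our simple groups are analogs of R\"over--Nekrashevych groups for a tree of infinite degree.
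\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

A self-similar group $G$ of automorphisms of the rooted $d$-ary tree gives rise to a R\"over--Nekrashevych group $V_d(G)$ \cite{scott84,roever99,nekrashevych04}, which has simple commutator subgroup. Skipper and Zaremsky \cite{skipper21} read the wreath recursion of $G$ as a cloning map in the sense of \cite{witzel18}, and used the resulting Stein--Farley complex to carry finiteness properties from $G$ up to $V_d(G)$. With Witzel \cite{skipper19} they then found examples in which $V_d(G)$ quasi-retracts onto $G$, so that finiteness properties also pass back down. This produced simple groups of type $\F_n$ but not $\F_{n+1}$. In this paper we determine exactly which groups can be modeled by a simple group in this way.

By a \emph{finiteness property} we mean type $\F_n$ or type $\FP_n(R)$, where $1\le n\le\infty$ and $R\ne0$ is a commutative unital ring. A finitely generated group $G$ is a \emph{quasi-retract} of a finitely generated group $\Gamma$ if there are maps $G\to\Gamma\to G$, Lipschitz for word metrics, whose composite is at bounded distance from the identity. Llosa Isenrich, Schesler and Wu \cite[Theorem~1.4]{llosa25} proved that every finitely generated subgroup of $\GL_n(\Q)$ is a subgroup and a quasi-retract of a simple group with the same finiteness properties. They asked whether this remains true over $\C$ \cite[Question~1.10]{llosa25}, and expected that an answer would need new techniques. It turns out that linearity is irrelevant.

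\begin{main:main}
Every finitely generated group $G$ is a subgroup of a finitely generated simple group $\Gamma$ with the following properties.
\begin{enumerate}
\item There is a Lipschitz map $\Gamma\to G$ restricting to the identity on $G$.
\item For all $n$ and $R$, $\Gamma$ is of type $\FP_n(R)$ if and only if $G$ is.
\item Unless $G$ is finitely presented with unsolvable word problem, for all $n$, $\Gamma$ is of type $\F_n$ if and only if $G$ is.
\item Elements of $G$ that are conjugate in $\Gamma$ are conjugate in $G$.
\end{enumerate}
\end{main:main}

The exception in (3) is forced, since finitely presented simple groups have solvable word problem \cite{kuznetsov58}. It never occurs for residually finite groups, so the question above has a positive answer.

\begin{main:linear}
Every finitely generated residually finite group, in particular every finitely generated linear group over any field, is a subgroup and a quasi-retract of a simple group with the same finiteness properties.
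\end{main:linear}

We also obtain a geometric counterpart of the Boone--Higman conjecture.

\begin{main:geometric}
Let $2\le n\le\infty$. A finitely generated group is a quasi-retract of a simple group of type $\F_n$ if and only if it is of type $\F_n$ and has solvable word problem.
\end{main:geometric}

Besides \cite{skipper19,llosa25}, there are two lines of closely related work. Belk and Zaremsky \cite{belk22} made every finitely generated group $G$ a quasi-retract of a finitely generated simple group, namely a twisted Brin--Thompson group, but their higher finiteness results require $G$ itself to act oligomorphically. In the other direction, recent embedding theorems produce overgroups that are as finite as possible. Extending a theorem of Leary \cite{leary18}, Bartholdi and Mikhailov \cite{bartholdi26} embed every countable group in a group of type $\FP_\infty$, and OpenAI \cite{openai26} embeds every finitely generated group with solvable word problem in a simple group of type $\F_\infty$. Such overgroups forget the finiteness properties of $G$, and cannot quasi-retract onto $G$ unless $G$ is already of type $\FP_\infty$.

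Self-similar groups of finite degree are residually finite, so the groups $V_d(G)$ are not available for general $G$. We instead let a group $K$ act self-similarly over a set $S$ that may be infinite, and use one cloning map for each point of $S$. This defines a Thompson-like group $V_S(K)$, to which the strategy of \cite{skipper21} applies.

\begin{main:inherit}
Let $K$ be self-similar over $S$, and suppose the action of $K$ on $S$ is oligomorphic. Any finiteness property shared by $K$ and the pointwise stabilizers of all finite subsets of $S$ also holds for $V_S(K)$.
\end{main:inherit}

To prove Theorem~\ref{thrm:main} we put $G$ inside a very finite permutation group $\Lambda$, called an envelope, and take $K=(\Sym(3)\wr\Lambda)\times G$. The factor $G$ acts trivially on $S$, so it is a direct factor of every stabilizer and dictates their finiteness properties. The recursion copies this factor into $\Lambda$, which makes the action on the tree faithful. It also leaves the factor unchanged in every state, which gives the quasi-retraction. When $G$ has solvable word problem we take the envelope from \cite{openai26}. For other $G$ we build one, using two results from \cite{bartholdi26}. These are the only places where our proofs depend on those preprints.

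Section~\ref{sec:groups} introduces the groups $V_S(K)$, and Section~\ref{sec:stein} treats their Stein--Farley complexes. Simplicity and quasi-retractions are the subject of Section~\ref{sec:simple}, and envelopes that of Section~\ref{sec:envelopes}. In Section~\ref{sec:main} we prove the main theorem and give applications.

\section{The groups}\label{sec:groups}

Throughout, $\N=\{0,1,2,\dots\}$ and groups act on the left. If $K$ acts on $S$ and $F\subseteq S$, then $K_F$ is the pointwise stabilizer of $F$, so $K_\emptyset=K$. The action is \emph{oligomorphic} if $K$ has finitely many orbits on $S^m$ for every $m$. We write $\FP_\infty$ for $\FP_\infty(\Z)$, which implies every $\FP_n(R)$. Each finiteness property is preserved by finite direct products and by passing to subgroups and overgroups of finite index.

\subsection{Self-similar groups}

\begin{definition}[Recursion, state]
Let a group $K$ act, not necessarily faithfully, on a non-empty set $S$. A \emph{recursion} is a function $K\times S\to K$, written $(k,x)\mapsto k|_x$, such that
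\[(kl)|_x=k|_{lx}\,l|_x\qquad(k,l\in K,\ x\in S).\]
We call $k|_x$ the \emph{state} of $k$ at $x$.
\end{definition}

Let $\Omega$ be the set of finite words in the alphabet $S\times\N$, with empty word $\eps$. A recursion defines an action of $K$ on $\Omega$, and states at all words, by
\[k(\eps)=\eps,\quad k\big((x,n)w\big)=(kx,n)\,k|_x(w),\qquad k|_\eps=k,\quad k|_{(x,n)w}=(k|_x)|_w.\]

\begin{definition}[Self-similar]
A group $K$ with an action on $S$ and a recursion is \emph{self-similar over $S$} if its action on $\Omega$ is faithful.
\end{definition}

Until the end of Section~\ref{sec:simple} we fix such a $K$, and view it as a subgroup of $\Sym(\Omega)$.

\subsection{Bricks}

We need two more kinds of injections $\Omega\to\Omega$. For $w\in\Omega$ let $p_w(v)=wv$. For a finitely supported function $\mu\colon S\to\N$ let
\[s_\mu(\eps)=\eps,\qquad s_\mu\big((x,n)w\big)=(x,n+\mu(x))w.\]
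Setting $(k\mu)(x)=\mu(k^{-1}x)$, we have
\begin{equation}\label{eq:rules}
kp_w=p_{k(w)}k|_w,\qquad ks_\mu=s_{k\mu}k,\qquad s_\mu s_\nu=s_{\mu+\nu},\qquad s_\mu p_w=p_{s_\mu(w)}\ \ (w\ne\eps).
\end{equation}

\begin{definition}[Basic map, brick]
A \emph{basic map} is a map $b=p_ws_\mu k$ with $k\in K$. Its image is the \emph{brick}
\[\Omega(w,\mu)=\{w\}\cup\{w(x,n)v\mid x\in S,\ n\ge\mu(x),\ v\in\Omega\},\]
and $w=b(\eps)$ is the \emph{root} of the brick.
\end{definition}

A brick determines $w$ and $\mu$, so $b$ determines $k$. We call $k$ the \emph{label} $\ell(b)$. By \eqref{eq:rules}, a product of basic maps is basic, and
\begin{equation}\label{eq:label}
\ell(bb')=\ell(b)|_{b'(\eps)}\,\ell(b').
\end{equation}

\begin{lemma}\label{lem:bricks}
The intersection of two bricks is a brick or is empty. If $b,b'$ are basic and $\im b'\subseteq\im b$, then $b^{-1}b'$ is basic, and it lies in $K$ if $\im b'=\im b$.
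\end{lemma}

\begin{proof}
We have $\Omega(w,\mu)\cap\Omega(w,\mu')=\Omega(w,\max(\mu,\mu'))$. A brick containing a word other than its root contains all extensions of that word, so bricks with different roots are nested or disjoint.

Let $b=p_ws_\mu k$ and $b'=p_{w'}s_{\mu'}k'$, with $\im b'\subseteq\im b$. If $w'=w$ then $\mu'\ge\mu$ and $b^{-1}b'=k^{-1}s_{\mu'-\mu}k'$. This is basic, and lies in $K$ when the images agree. Otherwise $w'=b(v)$ for some $v\ne\eps$. Then $bp_v=p_{w'}k|_v$, and so $b^{-1}b'=p_v(k|_v)^{-1}s_{\mu'}k'$.
\end{proof}

Define the \emph{predecessor} of the word $w(x,n)$ to be $w(x,n-1)$ if $n\ge1$, and $w$ if $n=0$. A \emph{stem} is a finite subset $T\subseteq\Omega$ that contains $\eps$ and is closed under taking predecessors, hence under taking prefixes. For $w\in T$ let $\mu_w(x)$ be the number of $n$ with $w(x,n)\in T$.

\begin{lemma}[Partitions]\label{lem:stems}
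The assignment $T\mapsto\{\Omega(w,\mu_w)\mid w\in T\}$ is a bijection from stems to partitions of $\Omega$ into finitely many bricks. Inclusion of stems corresponds to refinement of partitions.
\end{lemma}

\begin{proof}
The brick $\Omega(w,\mu_w)$ consists of the words whose longest prefix in $T$ is $w$. So we get a partition, with $T$ as its set of roots, and enlarging $T$ refines it. A refinement of a partition retains all its roots, which gives the converse.

Now take any partition into finitely many bricks, and let $T$ be its set of roots. Clearly $\eps\in T$. If $w\notin T$ then the brick containing $w$ contains all extensions of $w$, so none of them is in $T$. Suppose $\Omega(w,\mu)$ belongs to the partition. If $n\ge\mu(x)$ then $w(x,n)$ lies in this brick, and so is not in $T$. If $n<\mu(x)$ then the brick containing $w(x,n)$ does not contain $w$, and so has root $w(x,n)$. Hence $T$ is a stem and $\mu_w=\mu$.
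\end{proof}

\subsection{The group $V_S(K)$}

A \emph{region} is a finite disjoint union of bricks. Every brick $\Omega(w,\mu)$ belongs to a finite partition, namely the one given by the smallest stem containing $w$ and all $w(x,n)$ with $n<\mu(x)$. Thus regions are closed under complements, as well as intersections.

A bijection $f\colon U\to U'$ between subsets of $\Omega$ is \emph{piecewise basic} if there are finitely many basic maps $b_i$, whose images partition $U$, such that every $fb_i$ is basic. Such maps are closed under inverses, and under unions with disjoint domains and disjoint images. They are also closed under composition of partial maps. Indeed, let $g$ be piecewise basic via maps $d_j$. Whenever $\im fb_i$ meets $\im d_j$, Lemma~\ref{lem:bricks} gives basic maps $q,q'$ such that $fb_iq=d_jq'$ has the intersection as its image. Then $gf(b_iq)=(gd_j)q'$ is basic, and the images of the maps $b_iq$ partition the domain of $gf$.

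\begin{definition}[Chart, the group $V_S(K)$]
A \emph{chart} is a piecewise basic map with domain $\Omega$. It is \emph{proper} if its image is not $\Omega$. The group $V_S(K)$ consists of all piecewise basic permutations of $\Omega$.
\end{definition}

Note that $K\le V_S(K)$. There are stems of every positive size, so every non-empty region is the image of a chart.

Write $e_x=p_{(x,0)}$. For finite $F\subseteq S$ write $s_F$ for $s_\mu$ with $\mu$ the indicator function of $F$, and put $s_x=s_{\{x\}}$. The images of $s_F$ and the $e_x$ with $x\in F$ partition $\Omega$, and
\begin{equation}\label{eq:clone}
ke_x=e_{kx}\,k|_x,\qquad ks_F=s_{kF}\,k,\qquad s_Fe_x=e_x\ \ (x\notin F).
\end{equation}

\begin{remark}
We think of the pair $(e_x,s_x)$ as a caret pointing in the direction $x$. The first two equations in \eqref{eq:clone} say that pulling this caret through $k$ turns it to the direction $kx$, and replaces $k$ with the pair $(k|_x,k)$. This is the counterpart of the cloning maps in \cite{skipper21}. The idea of carets whose directions are permuted by an oligomorphic group comes from \cite{belk22}. There the carets cut a Cantor cube, and the group element is cloned unchanged. Here they cut a tree, and the recursion can be chosen freely.
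\end{remark}

\section{The Stein--Farley complex}\label{sec:stein}

Write $\Gamma=V_S(K)$. The argument in this section goes back to \cite{brown87,brown92,stein92,farley03}, and we follow the form it takes in \cite{skipper21}.

\subsection{Morse theory}

Suppose the vertices of a simplicial complex have heights in $\N$, with adjacent vertices at different heights. The \emph{descending link} of a vertex is the part of its link spanned by lower vertices. We use the standard combination of Brown's criterion with Bestvina--Brady Morse theory. See \cite[Proposition~3.2]{llosa25} for a formulation with arbitrary coefficients.

\begin{cit}\cite{brown87,bestvina97}\label{cit:brown}
Let a group act simplicially on a contractible complex with heights as above, preserving heights. Suppose that for each $q$ there are finitely many orbits of simplices with all vertices of height at most $q$, and that for each $m$ all vertices of sufficiently large height have $m$-connected descending links. Then any finiteness property shared by all simplex stabilizers holds for the group.
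\end{cit}

\begin{cit}\cite[Theorem~4.9]{belk19}\label{cit:ground}
Let $m,k\ge1$. If a finite flag complex has a simplex of dimension $mk$ such that every vertex of the complex is adjacent to all but at most $k$ vertices of the simplex, then the complex is $(m-1)$-connected.
\end{cit}

This extends to infinite flag complexes, by applying it to the finite full subcomplexes that contain the given simplex.

\subsection{Constructing the complex}

A \emph{piece} is a coset $cK$, where $c$ is a chart. Let $P$ be the set of all finite sets $u=\{c_1K,\dots,c_nK\}$ of pieces such that the images of the $c_i$ partition $\Omega$. The \emph{height} of $u$ is $|u|=n$. Write $u\le v$ if every piece of $v$ has the form $c_ibK$ with $b$ basic. The group $\Gamma$ acts on $P$ by left multiplication, preserving height and $\le$.

\begin{observation}[Coordinates]\label{obs:coords}
Fix $u=\{c_1K,\dots,c_nK\}$ and the representatives $c_i$. By Lemmas~\ref{lem:bricks} and~\ref{lem:stems}, the elements $v\ge u$ correspond bijectively to tuples of stems $(T_1,\dots,T_n)$. The pieces of $v$ are the $c_ip_ws_{\mu_w}K$ with $w\in T_i$, and $\le$ corresponds to inclusion in every entry.
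\end{observation}

In particular $P$ is a poset. By the definition of a chart, every element of $P$ lies below one whose pieces are represented by basic maps. Such elements lie above $\{K\}$, so any two of them have a common upper bound by Observation~\ref{obs:coords}. Thus $P$ is directed.

\begin{definition}[Splitting]
To \emph{split} the chart $c$ along a finite set $F\subseteq S$ is to replace the piece $cK$ with the pieces $cs_FK$ and $ce_xK$ for $x\in F$. Write $u\preceq v$ if $v$ is obtained by splitting a representative of each piece of $u$ along some finite, possibly empty, set. If moreover $|v|=|u|+1$, call $v$ a \emph{simple splitting} of $u$.
\end{definition}

By \eqref{eq:clone}, splitting $ck$ along $F$ has the same result as splitting $c$ along $kF$, so the choice of representatives does not matter. In coordinates, splitting $c_ip_ws_{\mu_w}$ along $F$ adds to $T_i$ the words $w(x,\mu_w(x))$ with $x\in F$. As $w$ and $x$ vary, these are exactly the words outside $T_i$ whose predecessor is in $T_i$. So $(T_i)\preceq(T_i')$ if and only if, for each $i$, we have $T_i\subseteq T_i'$ and every word in $T_i'\setminus T_i$ has its predecessor in $T_i$. It follows that if $u\le z\le v$ and $u\preceq v$, then $u\preceq z\preceq v$. It also follows that whenever $u\le v$ we can get from $u$ to $v$ by simple splittings.

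\begin{definition}[Stein--Farley complex]
Let $X$ be the subcomplex of the geometric realization $|P|$ consisting of the chains $u_0<\dots<u_m$ with $u_0\preceq u_m$.
\end{definition}

\begin{lemma}\label{lem:contractible}
The complex $X$ is contractible.
\end{lemma}

\begin{proof}
Suppose $u<v$ and $u\not\preceq v$, and use coordinates based at $u$. For $z\ge u$, obtain $\core(z)$ by intersecting each stem of $z$ with $\{\eps\}\cup(S\times\{0\})$. This is order preserving. For $z$ in the open interval $(u,v)$ we have
\[u<\core(z)\le z\quad\text{and}\quad\core(z)\le\core(v)<v.\]
Hence $|(u,v)|$ is contractible \cite[Section~1.5]{quillen78}. Now build $|P|$ from $X$ by attaching the closed intervals $|[u,v]|$ for such pairs, in increasing order of $|v|-|u|$. Each is contractible and is attached along the suspension of $|(u,v)|$, so $X\simeq|P|$. Finally, $|P|$ is contractible since $P$ is directed.
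\end{proof}

\begin{lemma}[Stabilizers and cocompactness]\label{lem:stabs}
The group $\Gamma$ is transitive on the vertices of each height. Every simplex stabilizer has a finite index subgroup isomorphic to a finite product of groups $K_F$ with $F$ finite. If $K$ is oligomorphic on $S$, then there are finitely many orbits of simplices below any given height.
\end{lemma}

\begin{proof}
Given vertices $u=\{c_1K,\dots,c_nK\}$ and $\{d_1K,\dots,d_nK\}$, the union of the maps $d_ic_i^{-1}$ is an element of $\Gamma$ taking the first to the second. Likewise, $\Stab(u)$ consists of the elements $\gamma$ with $\gamma c_i=c_{\rho(i)}k_i$, where $\rho\in\Sym(n)$ and $k_i\in K$ are arbitrary. So $\Stab(u)\cong\Sym(n)\wr K$.

The vertices $v\succeq u$ correspond to the finite subsets $E\subseteq\{1,\dots,n\}\times S$, with $|v|=n+|E|$. By \eqref{eq:clone} this correspondence is equivariant for the natural action of $\Sym(n)\wr K$. A simplex with least vertex $u$ is therefore a chain $\emptyset\subsetneq E_1\subsetneq\dots\subsetneq E_m$ of such subsets. Its stabilizer contains the pointwise stabilizer of $E_m$ in $K^n$ with finite index. If $K$ is oligomorphic, there are finitely many $K^n$-orbits of chains with $|E_m|$ below a given bound.
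\end{proof}

\subsection{Descending links}

Let $\Delta_n$ be the following simplicial complex. Its vertices are the tuples $(i,j,x,k)$ with $i\ne j$ in $\{1,\dots,n\}$, $x\in S$ and $k\in K$. A finite set of vertices spans a simplex if their first entries $i$ are distinct, their pairs $(j,x)$ are distinct, and no index occurs as both a first and a second entry. These conditions can be checked two vertices at a time, so $\Delta_n$ is a flag complex. The vertex $(i,j,x,k)$ will stand for merging the $i$th piece into the $j$th from the direction $x$, with a twist by $k$.

\begin{lemma}\label{lem:dlk}
The descending link in $X$ of a vertex $v=\{c_1K,\dots,c_nK\}$ is isomorphic to the barycentric subdivision of $\Delta_n$.
\end{lemma}

\begin{proof}
The descending link is the realization of the poset $\{u\mid u\preceq v,\ u\ne v\}$. Let $\Sigma$ be a simplex of $\Delta_n$, possibly empty. For each index $j$ that is not a first entry in $\Sigma$, let $F_j$ be the set of $x$ occurring in a vertex $(i,j,x,k)$ of $\Sigma$. Define a chart $d_j$ by
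\begin{equation}\label{eq:merge}
d_js_{F_j}=c_j,\qquad d_je_x=c_ik\quad\text{for }(i,j,x,k)\in\Sigma.
\end{equation}
The pieces $d_jK$ form a vertex $u(\Sigma)\preceq v$, and $u(\emptyset)=v$.

Conversely let $u\preceq v$, and let $dK$ be a piece of $u$, with $d$ split along $F$. Then $ds_FK=c_jK$, where $j$ is determined by $d(\eps)\in\im c_j$. Replacing $d$ with $dk$ replaces $F$ with $k^{-1}F$ and $ds_F$ with $ds_Fk$. So exactly one representative $d$ of the piece satisfies $ds_F=c_j$. For this representative, each $x\in F$ determines $i$ and $k$ with $de_x=c_ik$. Thus $u=u(\Sigma)$ for exactly one $\Sigma$.

The vertices between $u(\Sigma)$ and $v$ arise by splitting each $d_j$ along a subset $F'\subseteq F_j$. This releases the pieces $c_iK$ indexed by $F'$ and leaves the chart $d'=d_js_{F'}$. By \eqref{eq:clone} we have $d's_{F_j\setminus F'}=c_j$ and $d'e_x=d_je_x$ for $x\in F_j\setminus F'$. So these vertices are exactly the $u(\Sigma')$ with $\Sigma'\subseteq\Sigma$. Hence $\Sigma\mapsto u(\Sigma)$ is an order reversing isomorphism of posets.
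\end{proof}

\begin{theorem}\label{thrm:inherit}
Let $K$ be self-similar over $S$, and suppose the action of $K$ on $S$ is oligomorphic. Any finiteness property shared by $K$ and the pointwise stabilizers of all finite subsets of $S$ also holds for $V_S(K)$.
\end{theorem}

\begin{proof}
Fix $x\in S$ and $m\ge1$, and let $n\ge4m+2$. The vertices $(2l-1,2l,x,1)$ with $1\le l\le2m+1$ span a $2m$-simplex of $\Delta_n$. A vertex with first two entries $i,j$ is adjacent to the $l$th of these unless $\{i,j\}$ meets $\{2l-1,2l\}$, which happens for at most two $l$. So $\Delta_n$ is $(m-1)$-connected by Citation~\ref{cit:ground}. Together with Lemmas~\ref{lem:contractible}, \ref{lem:stabs} and~\ref{lem:dlk}, this lets us apply Citation~\ref{cit:brown} to the action on $X$.
\end{proof}

\section{Simplicity and quasi-retractions}\label{sec:simple}

\subsection{Simplicity}

For a chart $c$ and $\gamma\in\Gamma=V_S(K)$, let $c_*(\gamma)\in\Gamma$ equal $c\gamma c^{-1}$ on $\im c$ and the identity elsewhere. Let $c,d$ be charts whose images are disjoint and do not cover $\Omega$. Their \emph{swap} is the involution that equals $dc^{-1}$ on $\im c$, equals $cd^{-1}$ on $\im d$, and is the identity elsewhere. A swap lies in $f_*(\Gamma)$, for $f$ a proper chart with image $\im c\cup\im d$.

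The complement of the image of a proper chart is again the image of a chart. Gluing charts as in Lemma~\ref{lem:stabs}, we see that the homomorphisms $c_*\colon\Gamma\to\Gamma$ for proper $c$ are all conjugate in $\Gamma$. In the same way, all swaps are conjugate.

\begin{lemma}[Generators]\label{lem:gens}
If $K$ is transitive on $S$, then $\Gamma$ is generated by the swaps and the elements $c_*(k)$, for $c$ a proper chart and $k\in K$.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be the subgroup these generate. It contains the stabilizer $\Sym(n)\wr K$ of every vertex of height $n\ge3$. Since $K$ is transitive on $S$, this stabilizer is transitive on the simple splittings of the vertex.

Fix a vertex $u$ of height $3$. We claim that the vertices above $u$ of any given height lie in a single $\Gamma_0$-orbit. Indeed, two such vertices $z,z'>u$ are simple splittings of vertices $y,y'\ge u$. By induction $y'=\delta y$ with $\delta\in\Gamma_0$, and then $\delta z$ and $z'$ differ by an element of $\Stab(y')$.

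Now let $\gamma\in\Gamma$, and let $z$ be an upper bound of $u$ and $\gamma u$. Both $z$ and $\gamma^{-1}z$ lie above $u$, so $\gamma^{-1}z=\delta z$ for some $\delta\in\Gamma_0$. Then $\gamma\delta\in\Stab(z)\le\Gamma_0$, and so $\gamma\in\Gamma_0$.
\end{proof}

\begin{proposition}\label{prop:simple}
Suppose $K$ is transitive on $S$ and, for some $x\in S$, the states $k|_x$ of the elements $k$ fixing $x$ normally generate $K$. Then $V_S(K)$ is simple.
\end{proposition}

\begin{proof}
We first show that $\Gamma$ is perfect. The swap of $c$ and $d$ is the product of the swap of $ce_x$ and $de_x$ with the swap of $cs_x$ and $ds_x$. These are conjugate involutions, so swaps lie in $[\Gamma,\Gamma]$. Next, let $f(k)$ be the image of $c_*(k)$ in $\Gamma/[\Gamma,\Gamma]$. This is a homomorphism on $K$, independent of the proper chart $c$. If $kx=x$ then \eqref{eq:clone} gives
\[c_*(k)=(ce_x)_*(k|_x)\cdot(cs_x)_*(k),\]
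so $f(k|_x)$ is trivial. By hypothesis $f$ is therefore trivial, and $\Gamma$ is perfect by Lemma~\ref{lem:gens}.

Now let $N$ be a normal subgroup containing some $\gamma\ne1$, say $\gamma(v)=v'\ne v$. Choose a basic map $b$ with $b(\eps)=v$ such that $b'=\gamma b$ is basic. For the letter $a=(x,n)$, the words $b(a)$ and $b'(a)$ are obtained from $v$ and $v'$ by appending a letter whose second coordinate is at least $n$. For large $n$, neither word is a prefix of the other. Then $c=bp_a$ is a proper chart, and $\im c=b(a)\Omega$ is disjoint from $\gamma(\im c)=b'(a)\Omega$.

We finish with the usual double commutator argument. For $\alpha,\beta\in c_*(\Gamma)$, the element $\gamma\alpha^{-1}\gamma^{-1}$ commutes with $\alpha$ and $\beta$, so $[\alpha,\beta]=[\alpha\gamma\alpha^{-1}\gamma^{-1},\beta]\in N$. As $\Gamma$ is perfect, $N$ contains $c_*(\Gamma)$. Hence it contains $d_*(\Gamma)$ for every proper chart $d$, and $N=\Gamma$ by Lemma~\ref{lem:gens}.
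\end{proof}

\subsection{Quasi-retractions}

As in \cite{skipper19,belk22,llosa25}, we get a quasi-retraction by reading off a label at a base point.

\begin{definition}[Persistent retract]
A subgroup $G\le K$ is a \emph{persistent retract} if there is a homomorphism $\pi\colon K\to G$, restricting to the identity on $G$, such that $\pi(k|_x)=\pi(k)$ for all $k\in K$ and $x\in S$.
\end{definition}

\begin{proposition}\label{prop:retract}
Let $G$ be a persistent retract of $K$, and suppose $G$ and $\Gamma=V_S(K)$ are finitely generated. Then some Lipschitz map $\Gamma\to G$ restricts to the identity on $G$, and elements of $G$ that are conjugate in $\Gamma$ are conjugate in $G$.
\end{proposition}

\begin{proof}
For basic $b$ put $\pi(b)=\pi(\ell(b))$. By \eqref{eq:label} and persistence, $\pi(bb')=\pi(b)\pi(b')$. Given $\gamma\in\Gamma$ and $v\in\Omega$, choose a basic $b$ such that $v\in\im b$ and $\gamma b$ is basic, and set
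\[\pi(\gamma,v)=\pi(\gamma b)\,\pi(b)^{-1}.\]
This does not change when $b$ is replaced with $bq$ for basic $q$, so by Lemma~\ref{lem:bricks} it is independent of $b$. For fixed $\gamma$ it takes only finitely many values, and $\pi(g,v)=g$ for all $g\in G$ and all $v$. Choosing $b$ so that $\delta b$ and $\gamma\delta b$ are both basic, we get
\[\pi(\gamma\delta,v)=\pi(\gamma,\delta v)\,\pi(\delta,v).\]

Put $r(\gamma)=\pi(\gamma^{-1},\eps)^{-1}$. Then $r(g)=g$ for $g\in G$, and $r(\gamma)^{-1}r(\gamma a)=\pi(a^{-1},\gamma^{-1}\eps)^{-1}$. The last expression takes finitely many values as $a$ runs through a finite generating set and $\gamma$ runs through $\Gamma$. So $r$ is Lipschitz.

Finally suppose $g'\gamma=\gamma g$ with $g,g'\in G$. Apply $\pi(\cdot,\eps)$ to both sides. Since $g$ fixes $\eps$, we obtain $g'\,\pi(\gamma,\eps)=\pi(\gamma,\eps)\,g$.
\end{proof}

\begin{cit}\cite{alonso94}\label{cit:alonso}
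A quasi-retract of a finitely generated group $\Gamma$ has every finiteness property that $\Gamma$ has.
\end{cit}

The choice of coefficient ring plays no role here. By Brown's criterion \cite{brown87}, type $\FP_n(R)$ means that the reduced $R$-homology of the directed system of Rips complexes is essentially trivial in degrees below $n$. The structure maps of this system for a quasi-retract factor, up to homotopy and a change of scale, through those for $\Gamma$.

\section{Envelopes}\label{sec:envelopes}

\begin{definition}[Envelope]
An \emph{envelope} of a group $G$ is a group $\Lambda\ge G$ with a faithful, transitive, oligomorphic action on a set $D$, such that $\Lambda_F$ is of type $\FP_\infty$ for every finite $F\subseteq D$, including $F=\emptyset$. It is an \emph{$\F_\infty$-envelope} if all these groups are of type $\F_\infty$.
\end{definition}

Recall that an action is \emph{highly transitive} if it is transitive on $m$-tuples of distinct points for every $m$. The following is the result from which \cite{openai26} deduces its main theorem.

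\begin{cit}\cite[Sections~1.1 and~4]{openai26}\label{cit:openai}
Every finitely generated group with solvable word problem embeds in a group $\Lambda$ of type $\F_\infty$ that acts faithfully and highly transitively on a countably infinite set, with the pointwise stabilizer of each finite subset of type $\F_\infty$. In particular it has an $\F_\infty$-envelope.
\end{cit}

The rest of this section is needed only for groups with unsolvable word problem. We will construct an envelope that is isomorphic to one of its own ascending HNN extensions, so that the following tool can be applied to it repeatedly.

Let $m\ge1$, let $B$ be of type $\FP_m$, and fix an exact sequence
\[0\to Z\to P_m\to\dots\to P_0=\Z B\to\Z\to0\]
with each $P_i$ a finitely generated free $\Z B$-module. For each endomorphism $\alpha$ of $B$, choose an $\alpha$-semilinear chain map $P_*\to P_*$ lifting the identity of $\Z$, and let $\alpha_Z\colon Z\to Z$ be its restriction. Call an additive map $Z\to Z$ \emph{small} if its image lies in a finitely generated submodule. If $\alpha$ and $\beta$ have commuting images, write $\alpha\cdot\beta$ for the endomorphism $b\mapsto\alpha(b)\beta(b)$.

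\begin{cit}\cite[Lemma~5.1 and Theorem~E]{bartholdi26}\label{cit:bm}
If $\alpha$ and $\beta$ have commuting images, then $(\alpha\cdot\beta)_Z-\alpha_Z-\beta_Z$ is small. If $\alpha$ is injective and $\alpha_Z$ is small, then the ascending HNN extension of $B$ along $\alpha$ is of type $\FP_{m+1}$.
\end{cit}

\subsection{A finite family of homomorphisms}

The idea of playing idempotents in characteristics $2$ and $3$ against each other is taken from \cite[Section~2.1]{openai26}, where the next lemma also appears. We include a proof. The $e_{ij}$ are matrix units.

\begin{lemma}\label{lem:idempotents}
Let $\nu$ be a function from the idempotents of $M_3(\Fp)$ to an abelian group, with $\nu(e+f)=\nu(e)+\nu(f)$ whenever $ef=fe=0$. Then $p\,\nu(e_{11})=p\,\nu(e_{22})$.
\end{lemma}

\begin{proof}
Let $e=e_{11}+e_{33}$. For $y=be_{21}+ce_{23}$ put $\delta(y)=\delta(b,c)=\nu(e+y)-\nu(e)$. Suppose $e=f+f'$ is a sum of orthogonal idempotents. Then each of $f$ and $f+yf$ is an idempotent orthogonal to each of $f'$ and $f'+yf'$, and so $\delta(y)=\delta(yf)+\delta(yf')$. Taking $f'=e_{33}$ gives $\delta(b,c)=\delta(b,0)+\delta(0,c)$. Taking $f'=e_{31}+e_{33}$ gives $\delta(b,c)=\delta(b-c,0)+\delta(c,c)$. Together these show that $b\mapsto\delta(b,0)$ is additive. Hence $p\,\delta(1,0)=0$, that is, $p\,\nu(e_{11}+e_{21})=p\,\nu(e_{11})$.

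The hypothesis on $\nu$ is invariant under change of basis and under transposition. So $p\,\nu$ agrees on any two rank one idempotents with the same kernel, or with the same image. Now pass along the sequence $e_{11}$, $e_{11}+e_{21}$, $e_{12}+e_{22}$, $e_{22}$.
\end{proof}

For a set $D$ and $p\in\{2,3\}$, let $W_p=\Fp^3\otimes\Fp[D]$. We view $D$ as a subset of $W_p$ via $z\mapsto v_1\otimes z$, where $v_1$ is the first basis vector. For an idempotent $e\in M_3(\Fp)$ and any map $g\colon D\to D$, define a self-map of $W_p$ by
\[\alpha_e(g)=e\otimes g+(1-e)\otimes\id.\]
Then $\alpha_e$ is a homomorphism of monoids. If $e$ and $f$ are orthogonal, then $\alpha_e$ and $\alpha_f$ have commuting images and $\alpha_{e+f}=\alpha_e\cdot\alpha_f$. Put
\[Y(D)=\N\times\big(D\sqcup(W_2\setminus D)\sqcup(W_3\setminus D)\big).\]
For each $p$ there are two injections $j_0,j_1\colon\N\times W_p\to Y(D)$. The first is the inclusion. The second sends $(n,w)$ to $(n+1,w)$ if $w\in D$, and to $(n,w)$ otherwise. Let $\alpha_e^{p,i}(g)$ be the self-map of $Y(D)$ that equals $j_i(\id\times\alpha_e(g))j_i^{-1}$ on the image of $j_i$, and the identity elsewhere. Let $\iota(g)$ send $(0,z)$ to $(0,gz)$ for $z\in D$, and fix all other points.

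Let $\Phi$ be the finite family consisting of $\iota$ and all the $\alpha_e^{p,i}$. Each $\varphi\in\Phi$ is a monoid homomorphism from self-maps of $D$ to self-maps of $Y(D)$. For $y=(n,w)\in Y(D)$, let $\supp y$ be the finite set of elements of $D$ occurring in $w$. Then $\varphi(g)(y)$ depends only on the restriction of $g$ to $\supp y$.

\begin{lemma}\label{lem:vanish}
Regard $\Phi$ as a set of homomorphisms $\Sym(D)\to\Sym(Y(D))$. Let $\nu$ be a function from $\Phi$ to an abelian group, with $\nu(\alpha\cdot\beta)=\nu(\alpha)+\nu(\beta)$ whenever $\alpha,\beta\in\Phi$ have commuting images and $\alpha\cdot\beta\in\Phi$. Then $\nu(\iota)=0$.
\end{lemma}

\begin{proof}
For $g\in\Sym(D)$, the permutation $\alpha_{e_{22}}(g)$ fixes $D\subseteq W_p$ pointwise, while $\alpha_{e_{11}}(g)$ acts on it as $g$. Therefore
\[\alpha_{e_{22}}^{p,0}=\alpha_{e_{22}}^{p,1}\qquad\text{and}\qquad\alpha_{e_{11}}^{p,0}=\iota\cdot\alpha_{e_{11}}^{p,1},\]
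where the last two factors have disjoint supports. Lemma~\ref{lem:idempotents} and the first equation give $p\,\nu(\alpha_{e_{11}}^{p,0})=p\,\nu(\alpha_{e_{11}}^{p,1})$. The second equation then gives $p\,\nu(\iota)=0$. This holds for both $p=2$ and $p=3$.
\end{proof}

\subsection{Constructing the envelope}

Let $D_0=\emptyset$ and $D_{m+1}=\N\sqcup(Y(D_m)\times\Z\times\Z)$. An inclusion of sets induces an inclusion on applying $Y$, so the $D_m$ form an increasing sequence. Let $D$ be their union and let $Y=Y(D)$. Since supports are finite,
\[D=\N\sqcup U,\qquad\text{where }U=Y\times\Z\times\Z.\]
The sets $D$ and $Y$ are countably infinite. The \emph{rank} of $z\in D$ is the least $m$ with $z\in D_m$. Every point of $\supp y$ has smaller rank than $(y,i,n)$.

Identify $Y$ with $Y\times\{0\}\times\{0\}$, and extend permutations of $Y$ to $D$ by the identity. Then $\Phi$ becomes a set of endomorphisms of $\Sym(D)$, with images supported in $Y$. The endomorphism $\iota$ is injective, being conjugation by the injection $\beta\colon D\to Y$, $z\mapsto(0,z)$.

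Identify $D\setminus U$ with $(U\setminus\beta U)\times\{1,2,\dots\}$, as we may since both are countably infinite. Define a permutation $t$ of $D$ by
\[t=\beta\ \text{on }U,\qquad t(z,1)=z,\qquad t(z,m)=(z,m-1)\ \text{ for }m\ge2.\]
Then $D$ is the increasing union of the sets $t^{-m}U$, and
\begin{equation}\label{eq:t}
\iota(h)=tht^{-1}\qquad\text{whenever $h\in\Sym(D)$ is supported in $U$.}
\end{equation}

\begin{lemma}\label{lem:closed}
Every countable group $G$ embeds in a group $\Lambda=\langle t,u,s,a\rangle\le\Sym(D)$, with $u,s,a$ supported in $U$, such that $\Lambda$ contains all finitely supported permutations and $\varphi(\Lambda)\le\Lambda$ for all $\varphi\in\Phi$.
\end{lemma}

\begin{proof}
We start with a classical way of encoding countably many elements in one \cite{neumann59,galvin95}. Let $u(y,i,n)=(y,i+1,n)$. Let $s(y,0,n)=(y,0,n+1)$, with $s$ fixing all other points. Given permutations $g_i$ of $Y$ for $i\in\Z$, define
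\begin{equation}\label{eq:a}
a(y,i,n)=(g_iy,i,n)\qquad\text{for }n\ge0,
\end{equation}
with $a$ fixing all other points. Setting $a_i=u^{-i}au^i$, we have $a_isa_i^{-1}s^{-1}=g_i$. So $\Lambda$ contains every $g_i$.

We want the $g_i$ to include a faithful copy of $G$ in $\Sym(Y)$, all finitely supported permutations of $Y$, and the permutations $\varphi(t)$, $\varphi(u)$, $\varphi(s)$ and $\varphi(a)$ for $\varphi\in\Phi$. Only the $\varphi(a)$ are not given in advance. Reserve one index $i$ for each $\varphi\in\Phi$, and list the other permutations using the remaining indices. At the index reserved for $\varphi$, equation \eqref{eq:a} reads $a(y,i,n)=(\varphi(a)y,i,n)$. Its right side depends only on the values of $a$ at points of smaller rank, so \eqref{eq:a} defines a map $a\colon D\to D$ by induction on rank.

Define $\bar a$ in the same way, using $\varphi(\bar a)$ at reserved indices and $g_i^{-1}$ at the others. At a reserved index, with $n\ge0$, we have $\bar aa(y,i,n)=(\varphi(\bar aa)y,i,n)$. By induction on rank it follows that $\bar aa=\id$, and similarly $a\bar a=\id$. Thus $a$ is a permutation.

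Now $\Lambda$ contains $G$ and is preserved by $\Phi$. Every finite subset of $D$ is moved into $tU\subseteq Y$ by a power of $t$, so $\Lambda$ contains all finitely supported permutations of $D$.
\end{proof}

\begin{proposition}\label{prop:envelope}
The group $\Lambda$ is an envelope of $G$.
\end{proposition}

\begin{proof}
The action on $D$ is faithful and highly transitive. We first show that $\Lambda$ is isomorphic to its ascending HNN extension
\[E=\langle\Lambda,\tau\mid\tau h\tau^{-1}=\iota(h)\text{ for }h\in\Lambda\rangle.\]
Define $\Theta\colon E\to\Lambda$ by $\tau\mapsto t$ and $h\mapsto t^{-1}\iota(h)t$. Each $\iota(h)$ is supported in $U$, so by \eqref{eq:t} this respects the relations. Also by \eqref{eq:t}, $\Theta$ fixes $u$, $s$ and $a$, so it is onto. Every element of $E$ has the form $\tau^{-i}h\tau^j$, and if this lies in the kernel then $\iota(h)=t^{i-j}$. No non-zero power of $t$ is supported in $U$, so $i=j$ and $h=1$. Thus $E\cong\Lambda$.

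Being finitely generated, $\Lambda$ is of type $\FP_1$. Suppose it is of type $\FP_m$, and apply Citation~\ref{cit:bm} with $B=\Lambda$. For $\varphi\in\Phi$, let $\nu(\varphi)$ be the class of $(\varphi|_\Lambda)_Z$ in the group of additive maps $Z\to Z$ modulo small maps. This $\nu$ satisfies the hypothesis of Lemma~\ref{lem:vanish}, so $(\iota|_\Lambda)_Z$ is small. Hence $E\cong\Lambda$ is of type $\FP_{m+1}$. By induction $\Lambda$ is of type $\FP_\infty$.

It remains to show that $\Lambda_F\cong\Lambda$ for all finite $F$. We use a shift along a ray, as for Houghton groups and the shift-similar groups of \cite{mallery22}. Fix $z\in U\setminus\beta U$. Let $\sigma\colon D\to D$ send $(z,m)$ to $(z,m+1)$ for $m\ge1$, and fix all other points. It commutes with $u$, $s$ and $a$, and $\sigma t$ agrees with $t\sigma$ outside a finite set. So for $h\in\Lambda$ and $n\ge1$, the maps $\sigma^nh$ and $h\sigma^n$ agree outside a finite set.

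By high transitivity we may assume $F=\{(z,1),\dots,(z,n)\}$, which is the complement of $\sigma^nD$. The equation $h'\sigma^n=\sigma^nh$ defines an isomorphism $h\mapsto h'$ from $\Sym(D)$ to $\Sym(D)_F$. If either $h$ or $h'$ lies in $\Lambda$, then the two agree outside a finite set, and so both lie in $\Lambda$. Thus the isomorphism takes $\Lambda$ onto $\Lambda_F$.
\end{proof}

\section{The main theorem and examples}\label{sec:main}

\subsection{Proof of the main theorem}

\begin{theorem}\label{thrm:main}
Every finitely generated group $G$ is a subgroup of a finitely generated simple group $\Gamma$ with the following properties.
\begin{enumerate}
\item There is a Lipschitz map $\Gamma\to G$ restricting to the identity on $G$.
\item For all $n$ and $R$, $\Gamma$ is of type $\FP_n(R)$ if and only if $G$ is.
\item Unless $G$ is finitely presented with unsolvable word problem, for all $n$, $\Gamma$ is of type $\F_n$ if and only if $G$ is.
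\item Elements of $G$ that are conjugate in $\Gamma$ are conjugate in $G$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Lambda$, acting on $D$, be an envelope of $G$. If $G$ has solvable word problem we take an $\F_\infty$-envelope from Citation~\ref{cit:openai}, and otherwise we use Proposition~\ref{prop:envelope}. Put
\[K=(\Sym(3)\wr\Lambda)\times G,\qquad S=\{1,2,3\}\times D.\]
Write elements of $K$ as $k=(\rho;\lambda_1,\lambda_2,\lambda_3;g)$, with product
\[\big(\rho;(\lambda_i)_i;g\big)\big(\rho';(\lambda_i')_i;g'\big)=\big(\rho\rho';(\lambda_{\rho'(i)}\lambda_i')_i;gg'\big).\]
We identify $G$ with the second direct factor. Let $K$ act on $S$ by $k(i,z)=(\rho(i),\lambda_iz)$. This action is transitive and oligomorphic, and its kernel is $G$.

Define the state $k|_{(i,z)}$ by replacing the entry $\lambda_i$ of $k$ with $g$, viewed as an element of $\Lambda$, and keeping all other entries. This is a recursion. Indeed, for $x=(i,z)$, both $(kk')|_x$ and $k|_{k'x}\,k'|_x$ are obtained from $kk'$ by replacing its $i$th entry from $\Lambda$ with $gg'$.

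Suppose $k$ acts trivially on $\Omega$. Then it acts trivially on $S$, so $k=(1;1,1,1;g)$. Its state $(1;g,1,1;g)$ at $(1,z)$ also acts trivially on $S$, so $g=1$. Hence $K$ is self-similar over $S$. Let $\Gamma=V_S(K)$.

The elements $((2\ 3);1,1,1;1)$, $(1;1,\lambda,1;1)$ and $(1;1,1,1;g)$ all fix $x=(1,z)$. The first two are their own states at $x$, and as $\lambda$ varies they normally generate $\Sym(3)\wr\Lambda$. The third has state $(1;g,1,1;g)$. So these states normally generate $K$, and $\Gamma$ is simple by Proposition~\ref{prop:simple}.

For finite $F\subseteq S$, the group $K_F$ has a finite index subgroup $\Lambda_{F_1}\times\Lambda_{F_2}\times\Lambda_{F_3}\times G$, with each $F_i\subseteq D$ finite. By Theorem~\ref{thrm:inherit}, $\Gamma$ is of type $\FP_n(R)$ whenever $G$ is. In particular it is finitely generated. If $G$ has solvable word problem, the same theorem shows that $\Gamma$ is of type $\F_n$ whenever $G$ is.

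The projection $K\to G$ makes $G$ a persistent retract, so Proposition~\ref{prop:retract} gives (1) and (4). By Citation~\ref{cit:alonso}, $G$ has every finiteness property that $\Gamma$ has. This proves (2), and it proves (3) when $G$ has solvable word problem. Finally, if $G$ is not finitely presented then neither is $\Gamma$. Both groups are then of type $\F_1$ and not $\F_2$, so (3) holds in this case too.
\end{proof}

\subsection{Examples}

\begin{corollary}\label{cor:linear}
Every finitely generated residually finite group, in particular every finitely generated linear group over any field, is a subgroup and a quasi-retract of a simple group with the same finiteness properties.
\end{corollary}

\begin{proof}
Finitely generated linear groups are residually finite by Mal'cev's theorem, and finitely presented residually finite groups have solvable word problem by McKinsey's algorithm. So the exception in Theorem~\ref{thrm:main}(3) does not occur.
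\end{proof}

\begin{corollary}\label{cor:geometric}
Let $2\le n\le\infty$. A finitely generated group is a quasi-retract of a simple group of type $\F_n$ if and only if it is of type $\F_n$ and has solvable word problem.
\end{corollary}

\begin{proof}
One direction is Theorem~\ref{thrm:main}. Conversely, let $G$ be a quasi-retract of a simple group $\Gamma$ of type $\F_n$. Then $G$ is of type $\F_n$ by Citation~\ref{cit:alonso}, and its Dehn function is bounded above by that of $\Gamma$, up to the usual equivalence \cite{alonso90,alonso99}. A finitely presented group has solvable word problem exactly when its Dehn function has a recursive upper bound. This holds for $\Gamma$ by \cite{kuznetsov58}, and hence for $G$.
\end{proof}

\begin{example}[Undistorted embeddings]
By \cite[Theorem~1.1]{birget02}, a finitely generated group $G$ with solvable word problem is an undistorted subgroup of a finitely presented group whose Dehn function has a recursive upper bound. Applying Theorem~\ref{thrm:main} to that group, we see that $G$ is an undistorted subgroup of a finitely presented simple group.
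\end{example}

\begin{example}[Coefficient rings]
Every combination of the properties $\FP_n(R)$ that occurs for some finitely generated group also occurs for a simple group. For instance, Kropholler \cite{kropholler21} constructed groups that are of type $\FP_2(\Q)$ and of type $\FP_2(\Fp)$ for every prime $p$, but not of type $\FP_2(\Z)$. So there are simple groups with these properties.
\end{example}

\subsection{Questions}

A quasi-retraction bounds the Dehn function of $\Gamma$ only from below, and our construction offers no upper bound in terms of $G$ alone.

\begin{question}
Is the Dehn function of every finitely presented group with solvable word problem, if it grows fast enough, equivalent to the Dehn function of a finitely presented simple group?
\end{question}

The groups $V_S(K)$ contain every finite group, so they say nothing about finiteness conditions that bound the dimension.

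\begin{question}
Is every group with a finite classifying space and solvable word problem a quasi-retract of a simple group with a finite classifying space?
\end{question}

\begin{thebibliography}{BORS02}

\bibitem[Alo90]{alonso90} J.~M. Alonso. In\'egalit\'es isop\'erim\'etriques et quasi-isom\'etries. \emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 311:761--764, 1990.

\bibitem[Alo94]{alonso94} J.~M. Alonso. Finiteness conditions on groups and quasi-isometries. \emph{J. Pure Appl. Algebra}, 95:121--129, 1994.

\bibitem[AWP99]{alonso99} J.~M. Alonso, X.~Wang, and S.~J. Pride. Higher-dimensional isoperimetric (or Dehn) functions of groups. \emph{J. Group Theory}, 2:81--112, 1999.

\bibitem[BM26]{bartholdi26} L.~Bartholdi and R.~Mikhailov. Every countable group embeds in a group of type $\FP_n$. arXiv:2609.37562, 2026.

\bibitem[BF19]{belk19} J.~Belk and B.~Forrest. Rearrangement groups of fractals. \emph{Trans. Amer. Math. Soc.}, 372:4509--4552, 2019.

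\bibitem[BZ22]{belk22} J.~Belk and M.~C.~B. Zaremsky. Twisted Brin--Thompson groups. \emph{Geom. Topol.}, 26:1189--1223, 2022.

\bibitem[BB97]{bestvina97} M.~Bestvina and N.~Brady. Morse theory and finiteness properties of groups. \emph{Invent. Math.}, 129:445--470, 1997.

\bibitem[BORS02]{birget02} J.-C. Birget, A.~Yu. Ol'shanskii, E.~Rips, and M.~V. Sapir. Isoperimetric functions of groups and computational complexity of the word problem. \emph{Ann. of Math. (2)}, 156:467--518, 2002.

\bibitem[Bro87]{brown87} K.~S. Brown. Finiteness properties of groups. \emph{J. Pure Appl. Algebra}, 44:45--75, 1987.

\bibitem[Bro92]{brown92} K.~S. Brown. The geometry of finitely presented infinite simple groups. In \emph{Algorithms and classification in combinatorial group theory}, pages 121--136. Springer, 1992.

\bibitem[Far03]{farley03} D.~S. Farley. Finiteness and CAT(0) properties of diagram groups. \emph{Topology}, 42:1065--1082, 2003.

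\bibitem[Gal95]{galvin95} F.~Galvin. Generating countable sets of permutations. \emph{J. London Math. Soc. (2)}, 51:230--242, 1995.

\bibitem[Kro21]{kropholler21} R.~Kropholler. Constructing groups of type $\FP_2$ over fields but not over the integers. Preprint, 2021.

\bibitem[Kuz58]{kuznetsov58} A.~V. Kuznetsov. Algorithms as operations in algebraic systems. \emph{Uspekhi Mat. Nauk}, 13(3):240--241, 1958.

\bibitem[Lea18]{leary18} I.~J. Leary. Subgroups of almost finitely presented groups. \emph{Math. Ann.}, 372:1383--1391, 2018.

\bibitem[LSW25]{llosa25} C.~Llosa Isenrich, E.~Schesler, and X.~Wu. Infinitely presented simple groups separated by homological finiteness properties. arXiv:2510.01952, 2025.

\bibitem[MZ22]{mallery22} B.~Mallery and M.~C.~B. Zaremsky. Houghton-like groups from ``shift-similar'' groups. arXiv:2202.00822, 2022.

\bibitem[Nek04]{nekrashevych04} V.~Nekrashevych. Cuntz--Pimsner algebras of group actions. \emph{J. Operator Theory}, 52:223--249, 2004.

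\bibitem[NN59]{neumann59} B.~H. Neumann and H.~Neumann. Embedding theorems for groups. \emph{J. London Math. Soc.}, 34:465--479, 1959.

\bibitem[Ope26]{openai26} OpenAI. Simple $F_\infty$ overgroups of groups with decidable word problem. Preprint dated September 23, 2026, \url{https://github.com/openai/math}.

\bibitem[Qui78]{quillen78} D.~Quillen. Homotopy properties of the poset of nontrivial $p$-subgroups of a group. \emph{Adv. Math.}, 28:101--128, 1978.

\bibitem[R\"ov99]{roever99} C.~E. R\"over. Constructing finitely presented simple groups that contain Grigorchuk groups. \emph{J. Algebra}, 220:284--313, 1999.

\bibitem[Sco84]{scott84} E.~A. Scott. A construction which can be used to produce finitely presented infinite simple groups. \emph{J. Algebra}, 90:294--322, 1984.

\bibitem[SWZ19]{skipper19} R.~Skipper, S.~Witzel, and M.~C.~B. Zaremsky. Simple groups separated by finiteness properties. \emph{Invent. Math.}, 215:713--740, 2019.

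\bibitem[SZ21]{skipper21} R.~Skipper and M.~C.~B. Zaremsky. Almost-automorphisms of trees, cloning systems and finiteness properties. \emph{J. Topol. Anal.}, 13:101--146, 2021. arXiv:1709.06524.

\bibitem[Ste92]{stein92} M.~Stein. Groups of piecewise linear homeomorphisms. \emph{Trans. Amer. Math. Soc.}, 332:477--514, 1992.

\bibitem[WZ18]{witzel18} S.~Witzel and M.~C.~B. Zaremsky. Thompson groups for systems of groups, and their finiteness properties. \emph{Groups Geom. Dyn.}, 12:289--358, 2018.

\end{thebibliography}

\end{document}
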